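\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qt}[1]{\mathcal{A}_{#1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Ren}{\mathscr{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
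\newtheorem{convention}[theorem]{Convention}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity and flexibility of quantum tori]{Quantum tori are Lipschitz rigid and H\"older flexible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L87, 46L89, 46L35, 58B34.}
\keywords{Noncommutative metric geometry, quantum tori, Heisenberg modules, Lipschitz morphisms, Chern character, renormalization.}

\begin{abstract}
Simple quantum tori admit many *-isomorphisms which ignore their geometry. We prove that the regularity at which these isomorphisms disappear is exactly the Lipschitz regularity of noncommutative metric geometry. For $\Theta$ outside countably many proper algebraic sets, every Lipschitz *-isomorphism onto the quantum torus $\qt{\Theta}$ acts on $K$-theory as a change of basis of $\Z^n$, and every metrized equivalence bimodule is a Heisenberg module. Between badly approximable quantum tori, on the other hand, every unit preserving isomorphism of $K$-theory which respects the filtration given by the Chern character is induced by a *-isomorphism which is H\"older of every exponent less than one. In each dimension $n\geq 3$, there are quantum tori related by such a *-isomorphism and by no Lipschitz one.
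\end{abstract}
\maketitle

\section{Introduction}

Noncommutative metric geometry treats a C*-algebra with a Lipschitz seminorm as a generalized metric space \cite{Connes89,Rieffel98}. One of its goals is to understand how the metric governs the vector bundles and the $K$-theory of the algebra, and quantum tori are its basic examples. Latr\'emoli\`ere proved in \cite{Latremoliere20a} that the Heisenberg modules over quantum $2$-tori, with their canonical connections, are metrized quantum vector bundles, and in \cite{Latremoliere20b} that they depend continuously on the torus. Little of this geometry is visible in the underlying C*-algebras. Simple quantum tori are classified by their ordered $K$-theory \cite{ElliottEvans93,Phillips06}, so they have many *-isomorphisms which respect neither the Chern character nor the class of Heisenberg modules.

This paper asks whether the quantum metric rules out these isomorphisms, and by what margin. We prove that Lipschitz isomorphisms are rigid, and that the metric structure singles out the Heisenberg modules among equivalence bimodules. We also prove that there is no margin: the same Heisenberg modules can be used to construct exotic isomorphisms which are H\"older of every exponent less than $1$.

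\begin{notation}
Throughout, $n\geq 2$, the letters $\Theta$ and $\Theta'$ denote real skew-symmetric $n\times n$ matrices, and $\e(t)=\exp(2\pi\ii t)$. The quantum torus $\qt{\Theta}$ is the universal C*-algebra generated by unitaries $U^k$, $k\in\Z^n$, with $U^kU^l=\e(l\cdot\Theta k/2)U^{k+l}$. Those attached to the standard basis of $\Z^n$ are $U_1,\ldots,U_n$. For $\qt{\Theta'}$ we write $V^k$ and $V_1,\ldots,V_n$ instead. The dual action is $\alpha_y(U^k)=\e(y\cdot k)U^k$ for $y\in\R^n$, the generator of $t\mapsto\alpha_{ty}$ is $\delta_y$, and the canonical trace is $\tau$.
\end{notation}

\begin{convention}
We write $\K$ for the compact operators on whichever separable Hilbert space is at hand. A map on a quantum torus and its amplifications to matrices or to $\K\otimes\qt{\Theta}$ share the same symbol. In particular, $\tau$ also denotes $\mathrm{Tr}\otimes\tau$.
\end{convention}

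\begin{definition}
Let $\nu\in(0,1]$. An element $a$ of $\K\otimes\qt{\Theta}$ is \emph{$\nu$-H\"older} when $\sup_{y\neq0}|y|^{-\nu}\|\alpha_ya-a\|$ is finite. For $\nu=1$ we say \emph{Lipschitz}, we denote the supremum by $\Lip(a)$, and we set $\|a\|_\Lip=\|a\|+\Lip(a)$. A *-morphism between quantum tori is \emph{$\nu$-H\"older} when it maps Lipschitz elements to $\nu$-H\"older elements. It is \emph{Lipschitz} when it is $1$-H\"older, and \emph{almost Lipschitz} when it is $\nu$-H\"older for all $\nu<1$.
\end{definition}

The seminorm $\Lip$ is Rieffel's Lip-norm \cite{Rieffel98}, and Lipschitz *-morphisms are the morphisms of quantum metric spaces \cite{Latremoliere16}. We use two conditions on $\Theta$.

\begin{definition}
Let $H=\R^n\times\{0\}\subseteq\R^{2n}$, and define the lattice:
\begin{equation*}
\Gamma_\Theta=\{(k,x)\in\Z^n\times\R^n : x-\Theta k\in\Z^n\}\text{.}
\end{equation*}
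The matrix $\Theta$ is \emph{semistable} when $\dim(W\cap H)\leq\frac12\dim W$ for every subspace $W$ of $\R^{2n}$ spanned by vectors of $\Gamma_\Theta$. It is \emph{badly approximable} when $\inf\{|k||x| : (k,x)\in\Gamma_\Theta,\ k\neq0\}>0$.
\end{definition}

All matrices outside countably many proper algebraic sets are semistable. Badly approximable matrices are semistable and form a set of full Hausdorff dimension; see Lemma (\ref{dioph-lemma}).

The Chern character identifies $K_*(\qt{\Theta})$ with a lattice in the exterior algebra $\Lambda\R^n$. A homomorphism between $K$-groups thus extends to an endomorphism of $\Lambda\R^n$, which we call \emph{filtered} when it preserves $\bigoplus_{j\geq m}\Lambda^j\R^n$ for every $m$. Our main result reads as follows.

\begin{theorem}\label{main-thm}
Let $\psi:K_*(\qt{\Theta'})\to K_*(\qt{\Theta})$ be an isomorphism of $\Z/2$-graded groups with $\psi[1]=[1]$.
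\begin{enumerate}
\item Let $\Theta$ be semistable. Then $\psi$ is induced by a Lipschitz *-isomorphism if and only if $\psi=\Lambda g$ for some $g\in\mathrm{GL}_n(\Z)$ such that $\Theta'-g^{\mathsf T}\Theta g$ has integer entries.
\item Let $\Theta$ and $\Theta'$ be badly approximable. Then $\psi$ is induced by an almost Lipschitz *-isomorphism if and only if $\psi$ is filtered.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{main-cor}
\leavevmode
\begin{enumerate}
\item Let $n=2$ and $\theta=\Theta_{12}$ be irrational. Every Lipschitz automorphism of $\qt{\Theta}$ acts on $K_1=\Z^2$ with determinant $1$. If $\theta$ has bounded partial quotients, then every element of $\mathrm{GL}_2(\Z)$ is induced by an almost Lipschitz automorphism.
\item Let $n\geq3$. For every badly approximable $\Theta$, there is an almost Lipschitz *-isomorphism from $\qt{-\Theta}$ onto $\qt{\Theta}$. For a set of such $\Theta$ of full Hausdorff dimension, there is no Lipschitz one.
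\end{enumerate}
\end{corollary}

Earlier work concerns the two ends of the scale of regularity. At the continuous end, automorphisms of determinant $-1$ come from the theorem of Elliott and Evans \cite{ElliottEvans93} and from Elliott's classification \cite{Elliott93}. The isomorphism between $\qt{-\Theta}$ and $\qt{\Theta}$ is due to Q.~Lin \cite{Lin96} for $n=3$, and to Phillips \cite{Phillips06} in general. These constructions give no modulus of continuity, and we know of no earlier exotic isomorphism with a positive H\"older exponent. At the smooth end, Cuntz, Elliott, Goodman and Jorgensen \cite{CEGJ85} proved the determinant restriction, and classified smooth simple tori up to isomorphism under a Diophantine condition. Elliott and Li \cite{ElliottLi07} classified generic smooth tori up to Morita equivalence. These classifications do not require the isomorphisms to preserve adjoints, but they rely on a description of all derivations which is not available for Lipschitz algebras.

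Our proof of rigidity uses Schwarz's description of $K$-theory as a spinor module \cite{Schwarz98}, together with the mean ergodic theorem and a theorem of Faltings and W\"ustholz \cite{FW94}. Our proof of flexibility is a quantitative form of Elliott's approximate intertwining. It is organized as a contraction, in the manner of the conjugacy theorem for expanding maps \cite{Shub69}, with Heisenberg modules in the role of the expanding map. The resulting dichotomy is analogous to Onsager's for the Euler equations \cite{Isett18}.

Our results have three limits. We do not estimate the regularity of the inverses of our almost Lipschitz isomorphisms. We prove flexibility for badly approximable matrices only, not for almost all. We make no claim when $\Theta$ is not semistable.

The next section gathers the results which we quote. The following two sections compute the effect of a regular morphism on the Chern character and deduce rigidity. We then use Heisenberg modules to magnify a quantum torus at every scale, and derive from this a contraction on spaces of morphisms. The last section iterates this contraction.

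\section{Background on quantum tori and Heisenberg modules}

We start with an approximation property. For $\rho>0$, the triangle inequality gives $\|\alpha_ya-a\|\leq(1+|y|/\rho)\sup_{|z|\leq\rho}\|\alpha_za-a\|$. We convolve with a Fej\'er kernel whose first moment is at most $\rho$. This provides a number $K(\rho)$, independent of $\Theta$, such that every $a\in\K\otimes\qt{\Theta}$ satisfies:
\begin{equation}\label{fejer-eq}
\Big\|a-\sum_{|k|\leq K(\rho)}a_k\otimes U^k\Big\|\leq2\sup_{|z|\leq\rho}\|\alpha_za-a\|
\end{equation}
for some $a_k\in\K$ with $\|a_k\|\leq\|a\|$. A bounded family $(a_i)$ of elements of possibly different quantum tori is \emph{equicontinuous} when $\sup_i\|\alpha_za_i-a_i\|\to0$ as $z\to0$. Quantum tori form a continuous field \cite{Rieffel89}: the norm of a trigonometric polynomial with fixed matrix coefficients is continuous in $\Theta$.

For $y=(y_1,\ldots,y_j)\in(\R^n)^j$, the formula:
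\begin{equation*}
c_y(a_0,\ldots,a_j)=\sum_{\sigma}\operatorname{sgn}(\sigma)\,\tau\big(a_0\,\delta_{y_{\sigma(1)}}(a_1)\cdots\delta_{y_{\sigma(j)}}(a_j)\big)
\end{equation*}
defines a cyclic cocycle on the smooth algebra $\qt{\Theta}^\infty$. The Chern character $\ch=(\ch_j)_j$ of \cite{Connes80} is defined by letting $\langle\ch_j(\cdot),y_1\wedge\cdots\wedge y_j\rangle$ be a universal nonzero multiple of the pairing of $c_y$ with $K$-theory. In particular $\ch_0=\tau$. We write $\iota_x$ for the contraction by $x\in\R^n$ on $\Lambda\R^n$, and we set $\iota_\Theta=\frac12\sum_{a,b}\Theta_{ab}\iota_a\iota_b$, where $\iota_a$ is the contraction by the $a$-th basis vector.

\begin{theorem}[{\cite{Elliott84}; see also \cite{Rieffel88}}]
For a suitable choice of the universal multiples, $\ch$ is an isomorphism from $K_*(\qt{\Theta})$ onto $S_\Theta=\exp(\iota_\Theta)\Lambda\Z^n$.
\end{theorem}

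We identify $K_*(\qt{\Theta})$ with $S_\Theta$. The \emph{integer coordinates} of a class $s$ are $\exp(-\iota_\Theta)s\in\Lambda\Z^n$. They are locally constant along continuous fields, since the Chern character of a smooth section is continuous.

\begin{notation}
We endow $\R^{2n}$ with the quadratic form $Q(k,x)=k\cdot x$. The map $(k,m)\mapsto(k,\Theta k+m)$ is an isometry from $(\Z^{2n},Q)$ onto $\Gamma_\Theta$, so this lattice is even and unimodular. We set $\cl(k,x)=k\wedge\cdot+\iota_x$, so that $\cl(\lambda)^2=Q(\lambda)$, and:
\begin{equation*}
\exp(\iota_\Theta)\cl(k,m)\exp(-\iota_\Theta)=\cl(k,\Theta k+m)\text{.}
\end{equation*}
It follows that $\cl$ identifies the Clifford algebra of $\Gamma_\Theta\otimes\Q$ with $\End(S_\Theta\otimes\Q)$. By unimodularity, $\cl(\lambda)$ preserves $S_\Theta$ if and only if $\lambda\in\Gamma_\Theta$.
\end{notation}

A linear isometry of $Q$ which preserves $H$ has the form:
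\begin{equation}\label{parabolic-eq}
\gamma(k,x)=(G^{-\mathsf T}k+FGx,\;Gx)
\end{equation}
with $G$ invertible and $F$ skew-symmetric. There is such a $\gamma$ with $\gamma\Gamma_{\Theta'}=\Gamma_\Theta$ exactly when $\Theta'$ and $\Theta$ lie in the same orbit of the action of $\mathrm{SO}(n,n|\Z)$ defined in \cite{RieffelSchwarz99}. Heisenberg modules implement these isometries.

\begin{theorem}[{\cite{Rieffel88}, \cite[Section 5]{Schwarz98}, \cite[Section 4]{Li04}}]\label{heisenberg-thm}
Let $\gamma$ be as in Expression (\ref{parabolic-eq}), with $\gamma\Gamma_{\Theta'}=\Gamma_\Theta$. There is an $\qt{\Theta'}$-$\qt{\Theta}$ equivalence bimodule $\E$, called a Heisenberg bimodule, whose constant curvature connection integrates to a strongly continuous family $(T_z)_{z\in\R^n}$ of isometries with:
\begin{gather*}
T_z(b\xi a)=\alpha_{G^{-1}z}(b)\,T_z(\xi)\,\alpha_z(a)\text{,}\qquad
\langle T_z\xi,T_z\eta\rangle_{\qt{\Theta}}=\alpha_z\langle\xi,\eta\rangle_{\qt{\Theta}}\text{,}\\
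T_yT_z=\e(\pm y\cdot Fz/2)\,T_{y+z}\text{.}
\end{gather*}
It induces the map $|\det G|^{1/2}\exp(\pm F)\wedge\Lambda(G^{-\mathsf T})$ on $K$-theory, where $F$ is regarded as an element of $\Lambda^2\R^n$.
\end{theorem}

The signs depend on conventions and will play no role.

The matrix $\Theta$ is \emph{nondegenerate} when $\Theta k\notin\Z^n$ for all nonzero $k\in\Z^n$. A \emph{circle algebra} is a finite direct sum of matrix algebras over $C(\mathbb{T})$, and an \emph{AT algebra} is an inductive limit of circle algebras.

\begin{theorem}[{\cite{Rieffel88,Phillips06}, \cite[Section 7]{Elliott93}}]\label{classification-thm}
\leavevmode
\begin{enumerate}
\item If $\Theta$ is nondegenerate, then $\qt{\Theta}$ is a simple AT algebra of real rank zero with a unique tracial state. Projections over it satisfy cancellation, and a nonzero class in $K_0$ is positive if and only if its trace is positive.
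\item Between unital AT algebras of real rank zero, every isomorphism of the graded ordered groups $K_*$ which preserves the unit is induced by a *-isomorphism. Two unital *-morphisms which agree on $K_*$ are approximately unitarily equivalent.
\end{enumerate}
\end{theorem}

Here the positive cone of $K_*$ consists of the pairs $([e],[u])$, with $e$ a projection and $u$ a unitary in the corner of $e$. In the simple case, it is determined by the cone of $K_0$.

Following Dani \cite{Dani85}, we read Diophantine properties on the lattices $\Delta_N\Gamma_\Theta$, where $\Delta_N(k,x)=(k/N,Nx)$.

\begin{lemma}\label{dioph-lemma}
\leavevmode
\begin{enumerate}
\item If $\Theta$ is badly approximable, then the nonzero vectors of $\Delta_N\Gamma_\Theta$ are bounded away from $0$, uniformly in $N\geq1$.
\item If this lower bound holds along some sequence $N\to\infty$, then $\Theta$ is semistable. This is the case when $n=2$ and $\Theta_{12}$ is irrational.
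\item Semistable matrices are nondegenerate.
\item Badly approximable matrices form a set of full Hausdorff dimension. The matrices which are not semistable lie in countably many proper algebraic sets.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $|k|/N+N|x|\geq2\sqrt{|k||x|}$, while $N|x|\geq1$ if $k=0$ and $x\neq0$.

Let $W$ be spanned by vectors of $\Gamma_\Theta$. The covolume of $\Delta_N(W\cap\Gamma_\Theta)$ is $O(N^{\dim W-2\dim(W\cap H)})$. If the exponent is negative, then Minkowski's theorem gives short vectors for all large $N$. This proves (2); for $n=2$, let $N$ run over the denominators of the convergents of $\Theta_{12}$. For (3), if $\Theta k\in\Z^n$, then $(k,0)\in\Gamma_\Theta\cap H$.

The first assertion of (4) is Jarn\'ik's theorem for $n=2$. For $n\geq3$, it is the theorem of Kleinbock and Margulis \cite{KM96} on bounded orbits, applied to the flow $\Delta_N$ on $\mathrm{SO}(n,n)/\mathrm{SO}(n,n|\Z)$, whose expanding horospherical subgroup consists of the maps $(k,x)\mapsto(k,x+\Theta k)$. Last, in the coordinates $(k,m)$, each rational subspace violates semistability on an algebraic set of matrices $\Theta$. This set is proper because semistable matrices exist.
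\end{proof}

\section{The Chern character of H\"older and Lipschitz morphisms}

We show in this section that a morphism with a high enough H\"older exponent is filtered on $K$-theory, and that a Lipschitz isomorphism acts on the graded pieces through a single linear map. Both facts come from pulling back the cocycles $c_y$.

For a $j$-cochain $c$ on $\qt{\Theta}^\infty$, we set:
\begin{equation*}
\tilde c(k_1,\ldots,k_j)=c\big((U^{k_1}\cdots U^{k_j})^{-1},U^{k_1},\ldots,U^{k_j}\big)\text{,}
\end{equation*}
and we write $\Alt(c)$ for the antisymmetrization of $\tilde c$. For instance, $\tilde c_y(k_1,\ldots,k_j)=(2\pi\ii)^j\det(y_a\cdot k_b)$. The next lemma is a form of the computations in \cite{Connes85,Nest88}.

\begin{lemma}\label{cocycle-lemma}
Let $c$ be a continuous cyclic $j$-cocycle on $\qt{\Theta}^\infty$. Then $\Alt(c)$ is multilinear, and the pairing of $c$ with $K$-theory is a linear function of $(\ch_i)_{i\leq j}$. If $\Alt(c)=0$, then it is a linear function of $(\ch_i)_{i<j}$.
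\end{lemma}

\begin{proof}
Averaging $c$ over the dual action changes neither $\tilde c$ nor the pairing, so we assume that $c$ is invariant. The map $c\mapsto\tilde c$ identifies the complex of invariant continuous Hochschild cochains with the complex of group cochains of polynomial growth on $\Z^n$, with trivial coefficients. By the Koszul resolution, antisymmetrization identifies the cohomology of the latter with the alternating multilinear forms.

There is thus a linear combination $c'$ of the $j$-cocycles $c_y$ with $\Alt(c')=\Alt(c)$, and $c-c'$ is a Hochschild coboundary. We take $c'=0$ if $\Alt(c)=0$. By Connes' exact sequence, the cyclic class of $c-c'$ is the image of the class of a $(j-2)$-cocycle by the periodicity operator, and is zero if $j<2$. This operator preserves the pairing up to a constant. We conclude by induction on $j$.
\end{proof}

\begin{proposition}\label{filtered-prop}
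Let $\varphi:\qt{\Theta'}\to M_r(\qt{\Theta})$ be a *-morphism such that each $\varphi(V_a)$ is $\nu$-H\"older, with $\nu>\frac{n-2}{n-1}$. Then $\varphi_*$ is filtered.
\end{proposition}

\begin{proof}
We must show that $\ch_j\circ\varphi_*$ depends only on $(\ch_i)_{i\leq j}$. By parity, we may assume $j\leq n-2$. Fix $\beta$ with $\frac{j}{j+1}<\beta<\nu$.

Let $a_0,\ldots,a_j$ be smooth, of $\beta$-H\"older norm at most $1$, and let $a_b^{(s)}$ be the mollification of $a_b$ at scale $2^{-s}$. Then $\|a_b^{(s+1)}-a_b^{(s)}\|=O(2^{-s\beta})$, and the first derivatives of $a_b^{(s)}$ are $O(2^{s(1-\beta)})$. By cyclicity, we may put any one argument of $c_y$ in the slot which carries no derivative. Changing one argument at a time, we obtain:
\begin{equation*}
\big|c_y(a_0^{(s+1)},\ldots,a_j^{(s+1)})-c_y(a_0^{(s)},\ldots,a_j^{(s)})\big|=O\big(2^{-s(\beta-j(1-\beta))}\big)\text{,}
\end{equation*}
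which is summable in $s$. So $c_y$ extends to a cyclic cocycle on the closure of the smooth algebra for the $\beta$-H\"older norm. This Banach algebra contains the $\nu$-H\"older elements. It is inverse closed in $\qt{\Theta}$, so the extension has the same pairing with $K$-theory.

The H\"older norm of $\varphi(V^k)$ is $O(1+|k|)$. Hence $\varphi^*c_y$ is a continuous cyclic $j$-cocycle on $\qt{\Theta'}^\infty$, and Lemma (\ref{cocycle-lemma}) applies to it.
\end{proof}

For the rest of this section and the next, we work under the following assumptions.

\begin{hypothesis}\label{lip-hyp}
The matrix $\Theta$ is nondegenerate, $p\in M_r(\qt{\Theta})$ is a nonzero projection, and $\varphi:\qt{\Theta'}\to pM_r(\qt{\Theta})p$ is a *-isomorphism such that each $\varphi(V_a)$ is Lipschitz. We write $W^k=\varphi(V^k)$ and $\psi=\varphi_*$.
\end{hypothesis}

Since $p$ is full, $\psi$ is bijective. Let $\mathcal{M}$ be the von Neumann algebra of $(M_r(\qt{\Theta}),\tau)$, which is a factor, and let $\|a\|_2=\tau(a^*a)^{1/2}$. A Lipschitz element $a$ has derivatives $\delta_y(a)\in\mathcal{M}$, of norm at most $|y|\Lip(a)$, and they satisfy the Leibniz rule. The next lemma says that $\varphi$ is linear at high frequencies.

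\begin{lemma}\label{linear-lemma}
Assume Hypothesis (\ref{lip-hyp}). There is a real matrix $g$ such that, for all $y\in\R^n$:
\begin{equation*}
\big\|\delta_y(W^k)-2\pi\ii(y\cdot gk)W^k\big\|_2=o(|k|)\quad\text{as }|k|\to\infty\text{.}
\end{equation*}
\end{lemma}

\begin{proof}
Fix $y$ and set $b(k)=(W^k)^*\delta_y(W^k)p\in p\mathcal{M}p$. This element is skew-adjoint, because $p\delta_y(p)p=0$. The maps $\sigma_l=\Ad (W^l)^*$ define an action of $\Z^n$ on $p\mathcal{M}p$, and the Leibniz rule gives:
\begin{equation*}
b(k+l)=\sigma_l(b(k))+b(l)\text{.}
\end{equation*}
Thus $\|b(k)\|=O(|k|)$. Exchanging $k$ and $l$, we also get $\|\sigma_l(b(k))-b(k)\|\leq2\|b(l)\|$.

Let $\mathbb{E}_R$ be the average of $\sigma_l$ over $l\in\{0,\ldots,R-1\}^n$. Then $\|\mathbb{E}_Rb(k)-b(k)\|=O(R)$, uniformly in $k$. The $W^l$ generate the factor $p\mathcal{M}p$. By the mean ergodic theorem, $\mathbb{E}_Rb(k)$ therefore converges for $\|\cdot\|_2$ to $\tau(b(k))p/\tau(p)$. The scalar is imaginary, additive in $k$ and linear in $y$, so it equals $2\pi\ii(y\cdot gk)$ for some real matrix $g$.

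Now $k\mapsto\mathbb{E}_Rb(k)-2\pi\ii(y\cdot gk)p$ is again a cocycle for $\sigma$, and its values on the standard basis tend to $0$ for $\|\cdot\|_2$. Hence there are $\varepsilon_R\to0$ such that:
\begin{equation*}
\|b(k)-2\pi\ii(y\cdot gk)p\|_2\leq O(R)+\varepsilon_R|k|\text{.}
\end{equation*}
We conclude since $\delta_y(W^k)=W^kb(k)+\delta_y(p)W^k+W^k\delta_y(p)$.
\end{proof}

\begin{proposition}\label{leading-prop}
Assume Hypothesis (\ref{lip-hyp}). The matrix $g$ is invertible, and $\psi-\tau(p)\Lambda g$ strictly raises degrees in $\Lambda\R^n$.
\end{proposition}

\begin{proof}
The formula for $c_y$ makes sense on the Lipschitz algebra. It defines a cyclic cocycle there, since the derivatives of the Fej\'er means of a Lipschitz element converge boundedly for $\|\cdot\|_2$. The Lipschitz algebra is inverse closed, so the pairing with $K$-theory is unchanged. As $\Lip(W^k)=O(1+|k|)$, the cocycle $c=\varphi^*c_y$ is continuous on $\qt{\Theta'}^\infty$.

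For $R\in\N$, the elements $R^{-1}\delta_{y_a}(W^{Rk_b})$ are bounded in norm. By Lemma (\ref{linear-lemma}), they may be replaced one at a time by $2\pi\ii(y_a\cdot gk_b)W^{Rk_b}$ in the limit:
\begin{equation*}
\lim_{R\to\infty}R^{-j}\,\tilde c(Rk_1,\ldots,Rk_j)=\tau(p)(2\pi\ii)^j\det(y_a\cdot gk_b)\text{.}
\end{equation*}
Since $\Alt(c)$ is multilinear, it equals $\tau(p)\Alt(c_{g^{\mathsf T}y})$. By Lemma (\ref{cocycle-lemma}), the difference $\ch_j\circ\psi-\tau(p)\Lambda^jg\circ\ch_j$ depends only on $(\ch_i)_{i<j}$. Thus $\psi$ is block triangular with diagonal $\tau(p)\Lambda g$. As $\psi$ is invertible, so is $g$.
\end{proof}

\section{Lipschitz rigidity}

By Proposition (\ref{leading-prop}), the map $\psi$ normalizes Clifford multiplication up to terms of higher degree. We now use the integrality of $\psi$ to remove these terms.

A \emph{filtered space} is a finite dimensional $\Q$-vector space $X$ with a finite decreasing $\Z$-filtration $(F^m)_m$ of $X\otimes\R$. Its \emph{slope} is $\sum_m m\dim(F^m/F^{m+1})/\dim X$. It is \emph{semistable} when no nonzero $\Q$-subspace, with the induced filtration, has a larger slope. We filter $\Gamma_\Theta\otimes\Q$ by $F^{-1}=\R^{2n}$, $F^0=F^1=H$ and $F^2=0$. This space has slope $0$, and it is semistable exactly when $\Theta$ is.

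\begin{theorem}[{\cite{FW94}, \cite[Theorem 1.2.1]{DOR10}}]\label{FW-thm}
The tensor product of two semistable filtered spaces is semistable.
\end{theorem}

\begin{theorem}\label{rigidity-thm}
Assume Hypothesis (\ref{lip-hyp}), with $\Theta$ semistable. There is an isometry $\gamma$ of $Q$ such that $\gamma H=H$, $\gamma\Gamma_{\Theta'}=\Gamma_\Theta$ and $\psi\cl(\lambda)\psi^{-1}=\cl(\gamma\lambda)$ for all $\lambda$. Consequently:
\begin{enumerate}
\item $\Theta'$ and $\Theta$ lie in the same $\mathrm{SO}(n,n|\Z)$-orbit,
\item $p\qt{\Theta}^r$ is isomorphic to a Heisenberg module,
\item if $r=1$ and $p=1$, then $\psi=\Lambda g$, where $g\in\mathrm{GL}_n(\Z)$ and $\Theta'-g^{\mathsf T}\Theta g$ has integer entries.
\end{enumerate}
\end{theorem}

\begin{proof}
We filter $\End(S_\Theta\otimes\Q)$ by letting $F^m$ consist of the endomorphisms of $\Lambda\R^n$ which raise degrees by at least $m$. The operators $\cl(k,0)$ and $\cl(0,x)$ have degrees $1$ and $-1$. Antisymmetrized Clifford multiplication is therefore an isomorphism of filtered spaces:
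\begin{equation*}
\bigoplus_{a}\Lambda^a(\Gamma_\Theta\otimes\Q)\longrightarrow\End(S_\Theta\otimes\Q)\text{.}
\end{equation*}
Each exterior power is a direct summand of a tensor power. By Theorem (\ref{FW-thm}), both $\End(S_\Theta\otimes\Q)$ and its quotient $Y$ by $\cl(\Gamma_\Theta\otimes\Q)$ are semistable of slope $0$. Conjugation by $\psi$ is an isomorphism of filtered spaces from $\End(S_{\Theta'}\otimes\Q)$ onto $\End(S_\Theta\otimes\Q)$. So $X=\Gamma_{\Theta'}\otimes\Q$, which is a subspace of slope $0$ in the former, is semistable as well.

Let $T:X\to Y$ send $\lambda$ to the class of $\psi\cl(\lambda)\psi^{-1}$. This map is defined over $\Q$. Conjugation by $\Lambda g$ sends $\cl(k,x)$ to $\cl(gk,g^{-\mathsf T}x)$. By Proposition (\ref{leading-prop}), $T$ thus maps $F^m$ into $F^{m+1}$. Suppose that $T\neq0$. Its range has nonnegative slope for the quotient filtration from $X$, hence positive slope for the filtration induced by $Y$. This contradicts the semistability of $Y$, so $T=0$.

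We thus have $\psi\cl(\lambda)\psi^{-1}=\cl(\gamma\lambda)$ for a linear map $\gamma$. Squaring shows that $\gamma$ is an isometry. It preserves $H$ because $\psi$ is filtered. It maps $\Gamma_{\Theta'}$ onto $\Gamma_\Theta$ because $\psi S_{\Theta'}=S_\Theta$. This proves (1).

Write $\gamma$ as in Expression (\ref{parabolic-eq}). Since $\cl(0,x)1=0$ for all $x$, the class $\ch(p)=\psi(1)$ is annihilated by $\cl(Fz,z)$ for all $z$. Hence $\ch(p)$ is $\tau(p)$ times the exponential of an element of $\Lambda^2\R^n$. By \cite[Theorem 1.1]{AS01} and its proof, such a class is the class of a Heisenberg module. Cancellation gives (2).

If $p=1$, then $\psi(1)=1$, which forces $F=0$. Comparing leading terms, $\gamma(k,x)=(gk,g^{-\mathsf T}x)$. The maps $\psi$ and $\Lambda g$ fix $1$ and implement $\gamma$, so they are equal. The equality $\gamma\Gamma_{\Theta'}=\Gamma_\Theta$ gives first $g\in\mathrm{GL}_n(\Z)$, and then $g^{-\mathsf T}\Theta'k-\Theta gk\in\Z^n$ for all $k\in\Z^n$. This is (3).
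\end{proof}

We obtain a converse to the theorem of \cite{Latremoliere20a} that Heisenberg modules are metrized quantum vector bundles. We only need the following consequence of the definition of these bundles. The domain of the D-norm is dense, it is stable under the action of the Lipschitz elements, and the inner products of its elements are Lipschitz.

\begin{corollary}
Let $\Theta$ be semistable and let $\E$ be an $\qt{\Theta'}$-$\qt{\Theta}$ equivalence bimodule. Suppose that $\E$ is a metrized quantum vector bundle over $(\qt{\Theta},\Lip)$ for a D-norm whose domain is preserved by $V_1,\ldots,V_n$. Then $\E$ is isomorphic to a Heisenberg module over $\qt{\Theta}$, and $\Theta'$ is in the $\mathrm{SO}(n,n|\Z)$-orbit of $\Theta$.
\end{corollary}

\begin{proof}
By density, we can choose finitely many generators of $\E$ in the domain. Their Gram matrix is Lipschitz and has closed range, so its inverse square root on this range is Lipschitz as well. We thus obtain a Parseval frame $\xi_1,\ldots,\xi_r$ in the domain. The map $\varphi(b)=(\langle\xi_s,b\xi_t\rangle)_{s,t}$ satisfies Hypothesis (\ref{lip-hyp}), and $\E\cong\varphi(1)\qt{\Theta}^r$.
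\end{proof}

\section{Renormalization by Heisenberg modules}

We now turn to flexibility. In this section, we present a quantum torus, magnified by a factor $N$, as a corner of the matrices over another quantum torus. In this presentation, a Lipschitz element is a constant matrix up to an error of order $1/N$. The Diophantine condition keeps the magnified tori in a compact family.

\begin{lemma}\label{lattice-lemma}
Let $\Theta$ be badly approximable. There are matrices $\Theta_i$ and isometries $h_i$ of $Q$, for $i\in\N$, such that $h_0=1$, $h_iH=H$ and $h_i\Delta_{2^i}\Gamma_\Theta=\Gamma_{\Theta_i}$. The $h_i$ and their inverses are bounded, and the closure of $\{\Theta_i:i\in\N\}$ is a compact set of nondegenerate matrices.
\end{lemma}

\begin{proof}
By Lemma (\ref{dioph-lemma}) and Mahler's criterion, the lattices $\Delta_{2^i}\Gamma_\Theta$ form a relatively compact set. Along a convergent sequence we may choose convergent bases, whose integral Gram matrices are eventually constant. So every limit is isometric to $(\Z^{2n},Q)$ and has a hyperbolic basis $(e_a,f_a)_a$. After exchanging $e_a$ and $f_a$ for some indices, the span of the $f_a$ is transversal to the maximal isotropic subspace $H$. By compactness, the lattices $\Delta_{2^i}\Gamma_\Theta$ have bounded hyperbolic bases for which this transversality is uniform.

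For $i\geq1$, let $h_i$ be the isometry which preserves $H$ and maps $(f_a)_a$ to the standard basis of $\{0\}\times\R^n$. It is bounded, and so is its inverse. It maps $(e_a)_a$ to the graph of a bounded skew-symmetric matrix $\Theta_i$ over the standard basis of $H$. Hence it maps the lattice onto $\Gamma_{\Theta_i}$.

By Expression (\ref{parabolic-eq}), the maps $\Delta_Nh_i\Delta_N^{-1}$ and their inverses are bounded for $N\geq1$. So the nonzero vectors of $\Delta_N\Gamma_{\Theta_i}$ are bounded away from $0$, uniformly in $N\geq1$ and $i$. This passes to the limits of the $\Theta_i$, which are nondegenerate by Lemma (\ref{dioph-lemma}).
\end{proof}

We write $\qt{i}=\qt{\Theta_i}$, and we let $\Omega$ act on $\Lambda^a\R^n$ as multiplication by $2^{n/2-a}$. The isometry $J$ in the next proof is built by averaging the action $T$ against a bump function, as are the smoothing operators of \cite{Latremoliere20a}.

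\begin{proposition}\label{renormalization-prop}
Let $\Theta$ be badly approximable. There is $C_0\geq1$ with the following property. For all $i<j$, with $N=2^{j-i}$, there exist:
\begin{itemize}
\item a matrix $G$ with $\|G\|\leq C_0N$ and $\|G^{-1}\|\leq C_0/N$,
\item a representation $b\mapsto\bar b$ of $\qt{i}$ on a Hilbert space $\mathscr{H}$,
\item a *-isomorphism $\varpi=\varpi_{ij}$ from $\qt{i}$ onto a corner $p(\K(\mathscr{H})\otimes\qt{j})p$, with $\|p\|_\Lip\leq C_0$,
\end{itemize}
such that, for every matrix $b$ over $\qt{i}$ and every $z\in\R^n$:
\begin{gather}
\|\alpha_z\varpi(b)-\varpi(\alpha_{G^{-1}z}b)\|\leq C_0|z|\,\|b\|\text{,}\label{equiv-eq}\\
\|\varpi(b)-(\bar b\otimes1)p\|_\Lip+\|[\bar b\otimes1,p]\|_\Lip\leq\frac{C_0}{N}\Lip(b)\text{.}\label{slow-eq}
\end{gather}
Moreover $(\varpi_{ij})_*=\hat h_j\Omega^{j-i}\hat h_i^{-1}$. Here the $\hat h_i$ are filtered automorphisms of $\Lambda\R^n$ which are bounded with their inverses and positive in degree $0$, and $\hat h_0=1$.
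\end{proposition}

\begin{proof}
Let $\E_i$ be the Heisenberg $\qt{0}$-$\qt{i}$ bimodule of $h_i\Delta_{2^i}$ given by Theorem (\ref{heisenberg-thm}), with $\E_0=\qt{0}$. Its matrix $F_i$ is bounded, and its matrix $G_i$ is $2^i$ times a bounded matrix with bounded inverse. So it induces $\hat h_i\Omega^i$ on $K$-theory, with $\hat h_i$ as stated.

Let $\E=\E_i^*\otimes_{\qt{0}}\E_j$ and $G=G_jG_i^{-1}$. The tensor product of the action on $\E_i^*$ at $G^{-1}z$ with the action on $\E_j$ at $z$ is an action $T_z$ on $\E$. It satisfies the three identities of Theorem (\ref{heisenberg-thm}) with this $G$, and with multiplier $\e(y\cdot Fz)$ for a skew-symmetric $F$ bounded independently of $i$ and $j$. Let $\mathscr{H}$ be the completion of $\E$ for $\tau\langle\cdot,\cdot\rangle$, with $\qt{i}$ acting on the left.

Let $\mathscr{F}$ be the Hilbert $\qt{j}$-module obtained by completing the continuous $\Z^n$-periodic functions from $\R^n$ to $\E$, with:
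\begin{equation*}
(\zeta a)(y)=\zeta(y)\alpha_y(a)\text{,}\qquad\langle\zeta,\zeta'\rangle=\int_{\R^n/\Z^n}\alpha_{-y}\langle\zeta(y),\zeta'(y)\rangle\,dy\text{.}
\end{equation*}
The map sending $\xi\otimes a$ to $y\mapsto\xi\alpha_y(a)$ is a unitary from $\mathscr{H}\otimes\qt{j}$ onto $\mathscr{F}$. It preserves inner products because the dual action averages to $\tau$, and its range contains all the functions $y\mapsto\e(y\cdot k)\xi$. It turns $1\otimes\alpha_z$ into the translation by $z$, and $\bar b\otimes1$ into pointwise multiplication by $b$.

Let $f$ be a Lipschitz function from $\R^n$ to $\qt{i}$, supported well inside the cube $[-\frac12,\frac12]^n$. Define $J_f:\E\to\mathscr{F}$ on this cube by $(J_f\xi)(y)=f(y)T_y\xi$. This is a module map of norm at most $\|f\|_\infty$. It is compact since $\E$ is finitely generated and projective. For small $z$:
\begin{equation*}
(1\otimes\alpha_z)J_f=J_{f_z}T_z\quad\text{where}\quad f_z(y)=f(y+z)\e(-y\cdot Fz)\text{.}
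\end{equation*}
Let $|f|_1$ be the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$, so that $\|f_z-f\|_\infty=O(|z||f|_1)$. For two such functions $f$, $f'$ and for $b\in\qt{i}$, we get:
\begin{equation}\label{J-eq}
\alpha_z(J_fbJ_{f'}^*)=J_{f_z}\,\alpha_{G^{-1}z}(b)\,J_{f'_z}^*\text{,}\qquad\text{hence}\qquad\|J_fJ_{f'}^*\|_\Lip=O(|f|_1|f'|_1)\text{.}
\end{equation}

Fix a smooth real function $\chi$ supported in $[-\frac14,\frac14]^n$ with $\int\chi^2=1$. Then $J=J_\chi$ is an isometry. We set $\varpi(b)=JbJ^*$ and $p=JJ^*$. Expression (\ref{J-eq}) bounds $\|p\|_\Lip$ and gives Inequality (\ref{equiv-eq}) for small $z$; for other $z$, this inequality is trivial. Next:
\begin{equation*}
Jb-(\bar b\otimes1)J=J_f\quad\text{where}\quad f(y)=\chi(y)(\alpha_{G^{-1}y}b-b)\text{,}
\end{equation*}
and $|f|_1=O(\Lip(b)/N)$. So $r(b)=\varpi(b)-(\bar b\otimes1)p=J_fJ^*$ satisfies $\|r(b)\|_\Lip=O(\Lip(b)/N)$. Since $[\bar b\otimes1,p]=r(b^*)^*-r(b)$, Inequality (\ref{slow-eq}) follows. The same computations apply to matrices $b$, with the same constants.
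\end{proof}

\section{A contraction on spaces of morphisms}

A morphism between two magnified tori induces a morphism between the original tori. In this section, we make this operation precise, and we show that it contracts distances by a factor of order $1/N$. This rate is the source of the H\"older exponents close to $1$.

\begin{hypothesis}\label{flex-hyp}
The matrices $\Theta$ and $\Theta'$ are badly approximable, and $\psi:K_*(\qt{\Theta'})\to K_*(\qt{\Theta})$ is a filtered graded isomorphism with $\psi[1]=[1]$. We fix the data of Proposition (\ref{renormalization-prop}) for both matrices, with a common $C_0$, and we use primes for the data of $\Theta'$. We set:
\begin{equation*}
\psi_i=\hat h_i\,\Omega^i\psi\,\Omega^{-i}\,(\hat h'_i)^{-1}:K_*(\qt{i}')\to K_*(\qt{i})\text{.}
\end{equation*}
\end{hypothesis}

Thus $\psi_0=\psi$ and $\psi_j\circ(\varpi'_{ij})_*=(\varpi_{ij})_*\circ\psi_i$. Conjugation by $\Omega^i$ multiplies the block of $\psi$ from degree $a$ to degree $b$ by $2^{i(a-b)}$. Since $\psi$ and $\psi^{-1}$ are filtered, the $\psi_i$ and their inverses are bounded. Each $\psi_i$ also multiplies the trace by a positive constant. This is the only use we make of the filtration.

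We first choose a reference isomorphism at each scale. These have no regularity beyond equicontinuity.

\begin{lemma}\label{seed-lemma}
Assume Hypothesis (\ref{flex-hyp}). There exist $m\in\N$, projections $P_i\in M_m(\qt{i})$ with $\sup_i\Lip(P_i)<\infty$, and *-isomorphisms $\varphi_i^\circ$ from $\qt{i}'$ onto $\B_i=P_iM_m(\qt{i})P_i$ inducing $\psi_i$, such that:
\begin{enumerate}
\item $P_0$ is a scalar projection of rank one, so that $\B_0=\qt{\Theta}$,
\item $(\varphi_i^\circ(V_a))_i$ is equicontinuous for each $a$,
\item $((\varphi_i^\circ)^{-1}(P_ixP_i))_i$ is equicontinuous for each matrix $x$ of trigonometric polynomials with fixed coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
In integer coordinates, $\psi_i$ takes finitely many values. Choose a separable unital subalgebra $C(X)$ of $\ell^\infty(\N)$ which is generated by projections and contains $c_0$, the entries of $(\Theta_i)_i$ and $(\Theta'_i)_i$, and these coordinates. The space $X$ is compact, metrizable and totally disconnected, and $\N$ is a dense set of isolated points in it. Let $\mathfrak{A}$ and $\mathfrak{A}'$ be the section algebras of the two resulting fields of quantum tori over $X$. All their fibers are simple by Lemma (\ref{lattice-lemma}).

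Circle algebras are semiprojective \cite{Loring97}, so a circle subalgebra of a fiber lifts to a clopen neighborhood. The same holds for projections, unitaries, homotopies and invertible self-adjoint elements. We patch over finite clopen partitions, and use Theorem (\ref{classification-thm}) together with the local characterization of AT algebras \cite{Elliott93}. It follows that $\mathfrak{A}$ and $\mathfrak{A}'$ are AT algebras of real rank zero, whose $K$-theory is $C(X,\Lambda\Z^n)$ with the fiberwise order.

The $\psi_i$ extend to a locally constant family over $X$. In each fiber this family multiplies the trace by a positive constant, so it defines an order isomorphism from $K_*(\mathfrak{A}')$ onto $K_*(\mathfrak{A})$. We represent the image of $[1]$ by a smooth projection $P\in M_m(\mathfrak{A})$, which we take scalar of rank one at the point $0$. Theorem (\ref{classification-thm}) gives a *-isomorphism from $\mathfrak{A}'$ onto $PM_m(\mathfrak{A})P$ which induces our map. It matches the central projections according to their classes, so it is $C(X)$-linear. We evaluate it at the points of $\N$. Assertions (2) and (3) hold because the dual action is strongly continuous on the section algebras.
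\end{proof}

\begin{notation}
For *-morphisms $\varphi,\tilde\varphi:\qt{i}'\to\K\otimes\qt{i}$, we set:
\begin{equation*}
\dist(\varphi,\tilde\varphi)=\sup\{\|\varphi(b)-\tilde\varphi(b)\| : b\in\K\otimes\qt{i}',\ \|b\|_\Lip\leq1\}\text{,}\qquad\mu(\varphi,z)=\dist(\alpha_z\varphi,\varphi)\text{.}
\end{equation*}
This is a complete metric, bounded by $2$. By Inequality (\ref{fejer-eq}), it is uniformly equivalent to $\max_a\|\varphi(V_a)-\tilde\varphi(V_a)\|$, uniformly in $i$. Consequently:
\begin{equation*}
\omega(\rho)=\sup_i\sup_{|z|\leq\rho}\mu(\varphi_i^\circ,z)
\end{equation*}
tends to $0$ with $\rho$. We fix $\varepsilon=1/(16C_0)$ and $\rho_0>0$ such that $\omega(\rho_0)\leq\varepsilon$. From now on, $C$ denotes a constant which depends only on the choices made so far. In particular, it does not depend on $i$ or $j$.
\end{notation}

Fix $i<j$, and let $N$, $G$, $\varpi$, $\varpi'$ and $p'$ be given by Proposition (\ref{renormalization-prop}). A morphism $\varphi$ on $\qt{j}'$ yields a morphism $\varphi\circ\varpi'$ on $\qt{i}'$, whose unit $\varphi(p')$ depends on $\varphi$. We align this unit with a fixed Lipschitz projection.

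Average $\alpha_z\varphi_j^\circ(p')$ against a fixed smooth probability density supported in $\{|z|\leq\rho_0\}$. The result is within $1/16$ of the projection $\varphi_j^\circ(p')$. Let $q_0$ be its spectral projection for $[\frac12,\infty)$. Then $\|q_0-\varphi_j^\circ(p')\|\leq1/8$. By the holomorphic functional calculus and Inequality (\ref{slow-eq}):
\begin{equation}\label{q0-eq}
\Lip(q_0)\leq C\quad\text{and}\quad\|[\bar b\otimes1,q_0]\|\leq\frac{C}{N}\Lip(b)
\end{equation}
for all matrices $b$ over $\qt{i}'$.

For projections $q$ and $q_0$ with $\|q-q_0\|\leq1/4$, the element:
\begin{equation}\label{v-eq}
v(q,q_0)=q_0q\big(1-(q-q_0)^2\big)^{-1/2}
\end{equation}
is a partial isometry from $q$ to $q_0$. Expanding it as a power series shows that it is a Lipschitz function of the pair $(q,q_0)$. If $\dist(\varphi,\varphi_j^\circ)\leq2\varepsilon$, then $\|\varphi(p')-q_0\|\leq1/4$. We may thus define $v_\varphi=v(\varphi(p'),q_0)$, and the *-morphism:
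\begin{equation*}
Y_\varphi:b\in\qt{i}'\longmapsto v_\varphi\,\varphi(\varpi'(b))\,v_\varphi^*\text{,}
\end{equation*}
whose unit is $q_0$.

\begin{lemma}\label{contraction-lemma}
If $\varphi$ and $\tilde\varphi$ are within $2\varepsilon$ of $\varphi_j^\circ$, then $\dist(Y_\varphi,Y_{\tilde\varphi})\leq\frac{C}{N}\dist(\varphi,\tilde\varphi)$.
\end{lemma}

\begin{proof}
Let $b$ be a matrix over $\qt{i}'$ with $\|b\|_\Lip\leq1$. Write $u=\bar b\otimes1$ and $r=\varpi'(b)-up'$. The operator $u$ acts only on the Hilbert space factor, so $\varphi(up')=u\varphi(p')$. Therefore:
\begin{equation*}
Y_\varphi(b)=uq_0+[v_\varphi,u]v_\varphi^*+v_\varphi\varphi(r)v_\varphi^*\text{.}
\end{equation*}
The first term does not depend on $\varphi$. The maps $\varphi\mapsto\varphi(p')$ and $\varphi\mapsto v_\varphi$ are $C$-Lipschitz for $\dist$. By Inequality (\ref{slow-eq}), the maps $\varphi\mapsto\varphi(r)$ and $\varphi\mapsto[\varphi(p'),u]=\varphi([p',u])$ are bounded by $C_0/N$ and are $(C_0/N)$-Lipschitz. This settles the third term.

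For the second term, we apply the derivation $[\cdot,u]$ to the power series of Expression (\ref{v-eq}). Each resulting term has exactly one factor equal to $[\varphi(p'),u]$ or to $[q_0,u]$. The series converges geometrically, and so does the series of Lipschitz constants. With Inequality (\ref{q0-eq}), we find that $\varphi\mapsto[v_\varphi,u]$ is bounded by $C/N$ and is $(C/N)$-Lipschitz.
\end{proof}

We now use classification to bring $Y_{\varphi_j^\circ}$ back near the reference morphism at scale $i$. We have no control on the constant $D$ below. It will not matter, since conjugation by a fixed element does not affect the rate of contraction.

\begin{lemma}\label{intertwiner-lemma}
For all integers $l\geq1$ and all $\eta>0$, there is $D>0$ with the following property. For every $i$, with $j=i+l$, there is a partial isometry $w\in\K\otimes\qt{j}$ from $q_0$ to $\varpi(P_i)$ such that $\Lip(w)\leq D$ and:
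\begin{equation*}
\dist\big(\Ad w\circ Y_{\varphi_j^\circ},\ \varpi\circ\varphi_i^\circ\big)\leq\eta\text{.}
\end{equation*}
\end{lemma}

\begin{proof}
The morphisms $Y_{\varphi_j^\circ}$ and $\varpi\circ\varphi_i^\circ$ induce the same map on $K$-theory. For fixed $l$, their units $q_0$ and $\varpi(P_i)$ have bounded traces and bounded Lipschitz seminorms, and their values on each $V_a$ are equicontinuous in $i$.

We first show that such a projection $q$ is uniformly close to a finite matrix. The operator $(\mathrm{id}\otimes\tau)(q)$ is positive and of bounded trace. We identify its support with a coordinate subspace of $\ell^2(\N)$, using eigenvectors ordered by decreasing eigenvalue. Let $\pi_t$ be the projection onto the coordinates beyond the first $t$. Then $x=\pi_tq\pi_t$ is positive, it has bounded Lipschitz seminorm, and its average under the dual action has norm $O(1/t)$. For any state $f$, the function $z\mapsto f(\alpha_zx)$ on $\R^n/\Z^n$ is nonnegative and Lipschitz, with integral $O(1/t)$. Hence $\|\pi_tq\|^2=\|x\|=O(t^{-1/(n+1)})$.

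Suppose now that the lemma fails, and choose for each $D\in\N$ an index $i$ at which it fails. By the previous paragraph and Inequality (\ref{fejer-eq}), the values of both morphisms on the $V_a$ are uniformly approximated by finite matrices of trigonometric polynomials of bounded size and degree. Along a subsequence, $\Theta'_i$, $\Theta_j$ and all Fourier coefficients converge. By continuity of the field, we obtain two *-morphisms from a simple quantum torus $\qt{\infty}'$ to $\K\otimes\qt{\infty}$, where $\qt{\infty}$ is also a simple quantum torus. They agree on $K$-theory, since integer coordinates are locally constant.

By cancellation and Theorem (\ref{classification-thm}), a partial isometry between the units of these two morphisms intertwines them on the $V_a$ as accurately as we wish. We approximate it by a finite matrix $x$ of trigonometric polynomials, and we regard $x$ as a matrix over $\qt{j}$. Far along the subsequence, the polar part $w$ of $\varpi(P_i)xq_0$ is a partial isometry from $q_0$ to $\varpi(P_i)$ which satisfies the required estimate. By the holomorphic functional calculus, $\Lip(w)$ is bounded along the subsequence. This is a contradiction.
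\end{proof}

\begin{definition}
Let $\mathfrak{B}_i$ be the complete metric space of the unital *-morphisms $\varphi:\qt{i}'\to\B_i$ which induce $\psi_i$ and satisfy $\dist(\varphi,\varphi_i^\circ)\leq\varepsilon$. With $w$ as in Lemma (\ref{intertwiner-lemma}), the \emph{renormalization of type $(l,\eta)$} of $\varphi\in\mathfrak{B}_j$ is:
\begin{equation*}
\Ren\varphi=\varpi^{-1}\circ\Ad w\circ Y_\varphi\text{.}
\end{equation*}
For any matrix $x$ over $M_m(\qt{i})$, we also set $\Pi_\varphi(x)=v_\varphi^*w^*\varpi(x)wv_\varphi$.
\end{definition}

The map $\Ren\varphi$ is a unital *-morphism from $\qt{i}'$ to $\B_i$, and it induces $\psi_i$. The map $\Pi_\varphi$ is completely contractive. It restricts to an injective *-morphism from $\B_i$ to $\K\otimes\B_j$, and:
\begin{equation}\label{Pi-eq}
\Pi_\varphi\circ\Ren\varphi=\varphi\circ\varpi'\text{.}
\end{equation}

\begin{proposition}\label{step-prop}
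There is $C\geq C_0$, and for each type $(l,\eta)$ there is $D\geq1$, such that for all $i$, all $\varphi,\tilde\varphi\in\mathfrak{B}_{i+l}$ and all $z\in\R^n$, with $N=2^l$:
\begin{enumerate}
\item $\dist(\Ren\varphi,\Ren\tilde\varphi)\leq\frac{C}{N}\dist(\varphi,\tilde\varphi)$ and $\dist(\Ren\varphi,\varphi_i^\circ)\leq\eta+\frac{C}{N}\varepsilon$,
\item $\mu(\Ren\varphi,G^{-1}z)\leq\frac{C}{N}\mu(\varphi,z)+D|z|$,
\item $\|\alpha_z\Pi_\varphi(x)-\Pi_\varphi(\alpha_{G^{-1}z}x)\|\leq\big(C\mu(\varphi,z)+D|z|\big)\|x\|$ for all $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (1) follows from Lemmas (\ref{contraction-lemma}) and (\ref{intertwiner-lemma}), since $\varpi$ is completely isometric. The other two are trivial for $|z|>\rho_0$ once $D\geq2/\rho_0$. We thus assume $|z|\leq\rho_0$, so that $\alpha_z\varphi$ is within $2\varepsilon$ of $\varphi_j^\circ$.

We have $\alpha_z(v_\varphi)=v(\alpha_z\varphi(p'),\alpha_zq_0)$. By Inequality (\ref{q0-eq}), this element is within $C|z|$ of $v_{\alpha_z\varphi}$. It is therefore within $C(|z|+\mu(\varphi,z))$ of $v_\varphi$. Together with $\|\alpha_zw-w\|\leq\Lip(w)|z|$ and Inequality (\ref{equiv-eq}), this gives (3).

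It also shows that $\|\alpha_zY_\varphi(b)-Y_{\alpha_z\varphi}(b)\|\leq C|z|$ when $\|b\|_\Lip\leq1$. Let $a=\Ren\varphi(b)$, so that $\varpi(a)=wY_\varphi(b)w^*$. Using Inequality (\ref{equiv-eq}):
\begin{equation*}
\begin{split}
\|\alpha_{G^{-1}z}a-a\|&\leq C_0|z|+\|\alpha_z\varpi(a)-\varpi(a)\|\\
&\leq(C+2\Lip(w))|z|+\|Y_{\alpha_z\varphi}(b)-Y_\varphi(b)\|\text{.}
\end{split}
\end{equation*}
Lemma (\ref{contraction-lemma}) bounds the last term by $\frac{C}{N}\mu(\varphi,z)$, which proves (2).
\end{proof}

\section{Almost Lipschitz isomorphisms}

We now compose infinitely many renormalizations. To obtain a surjective limit, we must improve their accuracy from time to time, which increases the constant $D$. To obtain an almost Lipschitz limit, we postpone each improvement long enough for its cost to be negligible.

We keep Hypothesis (\ref{flex-hyp}), and $C$ is now the constant of Proposition (\ref{step-prop}). Consider a sequence of types $(l_r,\eta_r)_{r\geq1}$ with $l_r\to\infty$, $C2^{-l_r}\leq1/2$ and $\eta_r\leq\varepsilon/2$. Let $D_r$ be the largest of the constants $D$ of the first $r$ types, and let:
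\begin{equation*}
\varepsilon_r=\eta_r+C2^{-l_r}\varepsilon\leq\varepsilon\text{.}
\end{equation*}
Let $(t_r)_{r\geq1}$ be positive integers. We perform $t_1$ steps of the first type, then $t_2$ steps of the second type, and so on. This defines levels $0=i_0<i_1<\cdots$ and maps $\Ren_s:\mathfrak{B}_{i_s}\to\mathfrak{B}_{i_{s-1}}$. We write $N_s$, $G_s$ and $\varpi'_s$ for the data of step $s$.

Each $\Ren_s$ is $\frac12$-Lipschitz, and the spaces $\mathfrak{B}_i$ are nonempty, bounded and complete. There is thus a unique sequence $\varphi_s\in\mathfrak{B}_{i_s}$ with $\varphi_{s-1}=\Ren_s\varphi_s$ for all $s\geq1$. Its first term $\varphi_0:\qt{\Theta'}\to\qt{\Theta}$ is a unital *-morphism which induces $\psi$. It is injective since $\qt{\Theta'}$ is simple.

\begin{lemma}\label{onto-lemma}
For each $r$, there is $\varepsilon_r^*>0$, depending only on $r$ and $D_r$, such that $\varphi_0$ is surjective whenever $\varepsilon_{r+1}\leq\varepsilon_r^*$ for all $r$.
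\end{lemma}

\begin{proof}
Let $a\in\qt{\Theta}$ with $\|a\|_\Lip\leq1$. Fix $r$, and let $s$ be the last step of the $r$-th type. Then $\dist(\varphi_s,\varphi_{i_s}^\circ)\leq\varepsilon_{r+1}$ by Proposition (\ref{step-prop}). We set:
\begin{equation*}
\Pi=\Pi_{\varphi_s}\circ\cdots\circ\Pi_{\varphi_1}\text{,}\qquad I=\varpi'_s\circ\cdots\circ\varpi'_1\text{.}
\end{equation*}
The map $I$ is a *-isomorphism from $\qt{\Theta'}$ onto a corner of $\K\otimes\qt{i_s}'$. The map $\Pi$ is an injective *-morphism from $\qt{\Theta}$ to $\K\otimes\B_{i_s}$, and $\Pi\circ\varphi_0=\varphi_s\circ I$ by Equality (\ref{Pi-eq}).

We first bound the modulus of continuity of $\Pi(a)$, independently of $s$. Given $z$, let $z_s=z$ and $z_{t-1}=G_t^{-1}z_t$, so that $|z_{t-1}|\leq|z_t|/2$. Let $\mu_t=\mu(\varphi_t,z_t)$. By Proposition (\ref{step-prop}), $\mu_{t-1}\leq\frac12\mu_t+D_r|z_t|$ for $t\leq s$. Summing over $t$:
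\begin{equation*}
\sum_{t=1}^s\mu_t\leq2\mu_s+4D_r|z|\text{,}\qquad\text{while}\qquad\mu_s\leq\omega(|z|)+2\varepsilon_{r+1}\text{.}
\end{equation*}
Applying Assertion (3) of the same proposition $s$ times, we obtain:
\begin{equation*}
\begin{split}
\|\alpha_z\Pi(a)-\Pi(a)\|&\leq|z_0|+\sum_{t=1}^s\big(C\mu_t+D_r|z_t|\big)\\
&\leq(4C+3)D_r|z|+2C\omega(|z|)+4C\varepsilon_{r+1}\text{.}
\end{split}
\end{equation*}

Choose $\rho>0$ with $(4C+3)D_r\rho+2C\omega(\rho)\leq1/r$, and require $4C\varepsilon_r^*\leq1/r$. We apply Inequality (\ref{fejer-eq}) and compress by $P=P_{i_s}$. This shows that $\Pi(a)$ is within $4/r$ of a sum $\sum_xa_x\otimes PxP$, with $a_x\in\K$ and $\|a_x\|\leq1$. Here $x$ runs over the $m\times m$ matrices with a single nonzero entry, equal to some $U^k$ with $|k|\leq K(\rho)$. This finite index set depends only on $r$ and $D_r$.

Let $b_x=(\varphi_{i_s}^\circ)^{-1}(PxP)$. By Lemma (\ref{seed-lemma}), these elements are approximated by Lipschitz elements uniformly in the level $i_s$. So if $\varepsilon_r^*$ is small enough, in terms of $r$ and $D_r$ only, then $\sum_x\|\varphi_s(b_x)-PxP\|\leq1/r$. With $b=\sum_xa_x\otimes b_x$, we get $\|\Pi(a)-\varphi_s(b)\|\leq5/r$.

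The element $\Pi(a)$ lies in the corner of $\Pi(1)=\varphi_s(I(1))$. We may thus replace $b$ by $I(1)bI(1)$, which equals $I(b')$ for some $b'\in\qt{\Theta'}$. Then:
\begin{equation*}
\|a-\varphi_0(b')\|=\|\Pi(a)-\varphi_s(I(b'))\|\leq\frac5r\text{.}
\end{equation*}
As $r$ is arbitrary and the range of $\varphi_0$ is closed, this range contains $a$. Lipschitz elements are dense, so $\varphi_0$ is surjective.
\end{proof}

\begin{lemma}\label{holder-lemma}
Suppose that $2^{t_r}\geq(2^{l_{r+1}}D_{r+1})^r$ for all $r$. For each $\nu<1$, there is $C_\nu$ such that:
\begin{equation*}
\|\alpha_y\varphi_0(b)-\varphi_0(b)\|\leq C_\nu|y|^\nu\|b\|_\Lip
\end{equation*}
for all $y\in\R^n$ and all Lipschitz $b\in\K\otimes\qt{\Theta'}$.
\end{lemma}

\begin{proof}
Let $M_s=N_1\cdots N_s$, with $M_0=1$, and let $D(s)=D_r$ when step $s$ has the $r$-th type. Since $N_s\to\infty$, we have $s=o(\log M_{s-1})$. By our assumption, $D(s)N_s\leq M_{s-1}^{1/r}$ when step $s$ has the $(r+1)$-th type. There is thus $C'$, depending on $\nu$, such that for all $s\geq1$:
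\begin{equation*}
C^{2s}D(s)N_s\leq C'M_{s-1}^{1-\nu}\text{.}
\end{equation*}

We may assume $0<|y|<1$. Let $y_0=y$ and $y_s=G_sy_{s-1}$, so that $|y_s|\leq C^sM_s|y|$. Let $S$ be the first index with $M_S\geq1/|y|$. We iterate Assertion (2) of Proposition (\ref{step-prop}), and we use $\mu\leq2$ at the last level:
\begin{equation*}
\begin{split}
\mu(\varphi_0,y)&\leq\sum_{s=1}^S\frac{C^{s-1}}{M_{s-1}}D(s)|y_s|+\frac{2C^S}{M_S}\\
&\leq C'|y|\sum_{s=1}^SM_{s-1}^{1-\nu}+2C'M_S^{-\nu}\text{.}
\end{split}
\end{equation*}
Since $M_s\geq2M_{s-1}$, the sum is bounded by a constant multiple of $M_{S-1}^{1-\nu}\leq|y|^{\nu-1}$. Moreover $M_S^{-\nu}\leq|y|^\nu$. This proves our lemma.
\end{proof}

We summarize the last three sections in the following theorem.

\begin{theorem}\label{flexibility-thm}
Let $\Theta$ and $\Theta'$ be badly approximable. Every filtered graded isomorphism $\psi:K_*(\qt{\Theta'})\to K_*(\qt{\Theta})$ with $\psi[1]=[1]$ is induced by an almost Lipschitz *-isomorphism.
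\end{theorem}

\begin{proof}
We choose the types by induction. The first $r$ types determine $D_r$, hence $\varepsilon_r^*$. We then take $l_{r+1}$ large enough and $\eta_{r+1}$ small enough that $\varepsilon_{r+1}\leq\varepsilon_r^*$. These choices do not involve the integers $t_r$, which we choose afterwards as in Lemma (\ref{holder-lemma}). By Lemmas (\ref{onto-lemma}) and (\ref{holder-lemma}), $\varphi_0$ is an almost Lipschitz *-isomorphism, and it induces $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{main-thm})]
In (1), necessity is Theorem (\ref{rigidity-thm}), which applies since semistable matrices are nondegenerate. Conversely, if $\Theta'-g^{\mathsf T}\Theta g$ has integer entries, then we send $V_a$ to $U^{g_a}$, where $g_a$ is the $a$-th column of $g$. This defines a *-isomorphism which intertwines the dual actions up to the linear map $g^{\mathsf T}$. It is therefore Lipschitz, and it induces $\Lambda g$.

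In (2), necessity is Proposition (\ref{filtered-prop}), and sufficiency is Theorem (\ref{flexibility-thm}).
\end{proof}

\begin{proof}[Proof of Corollary (\ref{main-cor})]
Let $n=2$. Then $\Theta$ is semistable by Lemma (\ref{dioph-lemma}), and $g^{\mathsf T}\Theta g=(\det g)\Theta$. As $\theta$ is irrational, Theorem (\ref{main-thm}) forces $\det g=1$ for a Lipschitz automorphism. If $\theta$ has bounded partial quotients, then $\Theta$ is badly approximable. The map which is the identity on $K_0$ and any element of $\mathrm{GL}_2(\Z)$ on $K_1=\Z^2$ is filtered, so Theorem (\ref{flexibility-thm}) applies to it.

Let $n\geq3$, and let $\psi$ act on $\Lambda^j\R^n$ by $(-1)^{j(j-1)/2}$. It preserves $\Lambda\Z^n$ and conjugates $\iota_{-\Theta}$ to $\iota_\Theta$, so it maps $S_{-\Theta}$ onto $S_\Theta$. It is filtered and fixes $1$. Since $-\Theta$ is badly approximable whenever $\Theta$ is, Theorem (\ref{flexibility-thm}) gives an almost Lipschitz *-isomorphism.

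A Lipschitz *-isomorphism can exist only if $\Theta+g^{\mathsf T}\Theta g$ has integer entries for some $g\in\mathrm{GL}_n(\Z)$. The linear map $\Theta\mapsto\Theta+g^{\mathsf T}\Theta g$ is never zero. Indeed, if $\Lambda^2g=-1$ with $n\geq3$, then the eigenvalues of $g$ would be all equal to $\ii$ or all equal to $-\ii$, which is impossible for a real matrix. So $\Theta$ must lie in one of countably many proper affine subspaces. By Lemma (\ref{dioph-lemma}), the badly approximable matrices outside these subspaces form a set of full Hausdorff dimension.
\end{proof}

\end{document}
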